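# An elliptic regularization approach to the harmonic map heat flow into singular spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global solutions of the harmonic map heat flow from an open subset of $\mathbb R^n$ into singular spaces that may have positive curvature. The targets include all compact spaces with curvature bounded above and all finite Euclidean polyhedra, with no condition on the links. The solutions are Hölder continuous outside a closed set of parabolic codimension at least two. Outside this set they are Lipschitz wherever the target has curvature bounded above. For conical targets, such as Almgren's space of $Q$-points, the singular set is empty. This extends the theorem of Chen and Struwe to singular targets.

## 1. Introduction

We prove global existence and partial regularity for the harmonic map heat flow into singular spaces, without assuming nonpositive curvature. For smooth targets there are two classical existence theorems: that of Eells and Sampson [ES64] for nonpositive curvature, and that of Chen and Struwe [CS89] for arbitrary compact manifolds. The first has been extended to CAT(0) spaces. To our knowledge, the extension of the second to singular targets has remained open. The energy is then no longer convex, while the penalization and the Bochner formula of [CS89] need a smooth target.

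We use the strategy that Paiano and Velichkov [PV26] apply to the Stefan problem. One minimizes an exponentially weighted functional over whole evolutions and obtains energy bounds by varying the time variable. The law on the free interface is not imposed, but is recovered from the variations in the limit. Here the interface is the set where the map meets the singular strata of the target.

The results are presented in the following order.

- Sections 1.1 and 1.2 fix the notation, the targets and the notion of solution.
- Section 1.3 describes the scheme and states the main result, Theorem 1.5.
- Section 1.4 states a comparison inequality and its consequences.
- Section 1.5 explains the proof, and Section 1.6 gives the plan.

### 1.1. Notation

*Space-time sets.* Let $n\ge2$ and $N=n+1$. The set $D\subset\mathbb R^n$ is open, and $D_\infty=D\times(0,\infty)$. We use the parabolic norm $|(x,t)|=\max\{|x|,|t|^{1/2}\}$. Its open balls are $P_r(z)$ in $\mathbb R^n\times\mathbb R$ and $Q_r(z)$ in $\mathbb R^N\times\mathbb R$, and $\mathcal P^k$ is the associated Hausdorff measure. The operators $\nabla$ and $\Delta$ act in space.

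*Targets.* The metric space $(X,d)$ is locally compact, with open balls $\mathcal B_R(q)$. The oscillation of a map is the diameter of its image.

*Sobolev maps.* All maps send compact sets to relatively compact sets. We write $u\in W^{1,2}_{loc}(\Omega;X)$ if the functions $f\circ u$, with $f$ 1-Lipschitz, lie in $W^{1,2}_{loc}$ and their gradients have a common majorant in $L^2_{loc}$. We use the following standard facts [KS93, LW17].

- Almost everywhere, $u$ has an approximate metric differential. This is a seminorm $\xi\mapsto|\partial_\xi u|$, and it obeys the chain rule under changes of variables.
- As $h\downarrow0$, the quotients $h^{-1}d(u(\cdot+h\xi),u)$ converge to $|\partial_\xi u|$ in $L^2_{loc}$, with norms bounded locally uniformly in $\xi$.
- For $0\le\phi\in C_c(\Omega)$, the integral $\int\phi|\partial_\xi u|^2$ is lower semicontinuous under $L^2_{loc}$ convergence.
- The Rellich theorem, the Poincaré inequalities and Morrey's lemma hold.

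### 1.2. Admissible targets and weak solutions: definitions

A *cone* $\mathcal C$ is the Euclidean cone over a compact metric space $Y$. Its distance is
$$d\big((a,y),(b,y')\big)^2=a^2+b^2-2ab\cos\min\{d_Y(y,y'),\pi\}.$$
We denote the vertex by $o$ and set $|x|=d(o,x)$. For CAT($\kappa$) spaces we refer to [BH99], and we always take $\kappa\ge0$.

**Definition 1.1** (Admissible targets). The space $X$ has *depth* $0$ if each point is the centre of a closed ball that is a compact CAT($\kappa$) space for some $\kappa$. It has *depth at most* $k$ if each point is the centre of an open ball such that one of the following holds:

- the ball has depth at most $k-1$;
- the ball is isometric, centre to centre, to a ball about $(0,o)$ in some $\mathbb R^j\times\mathcal C$, where $j\geq0$ and $\mathcal C\setminus\{o\}$ has depth at most $k-1$.

We call $X$ *admissible* if it has finite depth.

The cone angles are unrestricted. Appendix A shows that the class contains Euclidean polyhedra, flat orbifolds and cones over closed Riemannian manifolds.

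For admissible $X$ we have $|\partial_\xi u|^2=\pi_u(\xi,\xi)$ for a nonnegative symmetric bilinear form $\pi_u$ (Lemma 2.1). We set $|\nabla u|^2=\sum_i\pi_u(e_i,e_i)$, summing over the space directions, and $E(g)=\int_D|\nabla g|^2$.

**Definition 1.2** (Model balls). We call $\mathcal B_R(q)$ a *model ball*, with constant $\gamma\in[\frac12,1]$, in two cases.

- *Conical type.* It is isometric, centre to centre, to the ball of radius $R$ about the vertex of a cone. Then $\gamma=1$.
- *CAT($\kappa$) type.* It is a CAT($\kappa$) space and $\kappa R^2\le1$. Then $\gamma=1-\kappa R^2/2$.

Every point of an admissible space is the centre of a model ball.

**Definition 1.3** (Weak and stationary solutions). Let $O\subset\mathbb R^n\times\mathbb R$ be open. A map $u\in W^{1,2}_{loc}(O;X)$ is a *weak solution* if, for every model ball $\mathcal B_R(q)$, the function $\varrho=d(q,u)$ satisfies
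$$\iint \varrho\,\partial_t\varrho\,\psi+\varrho\nabla\varrho\cdot\nabla\psi+\gamma|\nabla u|^2\psi\le0,\tag{1.1}$$
with equality for balls of conical type. The test functions are $\psi=\phi\,\zeta(\varrho)$, with $0\le\phi\in C_c^\infty(O)$ and $0\le\zeta\in C_c^\infty([0,R))$.

The solution is *stationary* in $O$ if, for all such $\phi$ and all $Y\in C_c^\infty(O;\mathbb R^n)$,
$$\iint\tfrac12|\nabla u|^2\operatorname{div}Y-\pi_u:\nabla Y=\iint\pi_u(\partial_t,Y),\tag{1.2}$$
$$\iint\phi|\partial_tu|^2\le\iint\tfrac12|\nabla u|^2\partial_t\phi-\pi_u(\partial_t,\nabla\phi).\tag{1.3}$$

**Remark 1.4** (About the definition). For continuous $u$, condition (1.1) says that
$$(\Delta-\partial_t)\,d(q,u)^2\ge2\gamma|\nabla u|^2\qquad\text{in }u^{-1}(\mathcal B_R(q)).\tag{1.4}$$
This is a parabolic form of the description of harmonic maps by convex functions [Ish79, GS92]. In a chart $\mathbb R^j\times\mathcal C$, subtracting the equalities for two centres $(h,o)$ and $(h',o)$ shows that the Euclidean component solves the heat equation. Conditions (1.2) and (1.3) are the usual stationarity conditions; compare [Fel94]. Across an interface, (1.2) is the balance of forces.

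### 1.3. Existence and partial regularity via elliptic regularization

Let $X$ be compact or a cone, and let $g\in W^{1,2}_{loc}(D;X)$ be bounded, with $E(g)<\infty$. In the first case put $K=X$. In the second, let $K$ be a closed ball about the vertex containing $g(D)$.

The class $\mathcal U(g)$ consists of the bounded Sobolev maps $u:D_\infty\to X$ such that

- $|\partial_tu|$ and $|\nabla u|$ belong to $L^2(D\times(0,T))$ for all $T$;
- $u(\cdot,0)=g$, and $d(u(\cdot,t),g)\in H^1_0(D)$ for almost every $t$.

On this class we consider
$$\mathcal F_\varepsilon(u)=\iint_{D_\infty}\frac{e^{-t/\varepsilon}}{\varepsilon}\Big(\varepsilon|\partial_tu|^2+|\nabla u|^2\Big)\,dx\,dt .$$

**Theorem 1.5** (Convergence of the scheme and partial regularity). *Let $X$ be an admissible space that is compact or a cone, and let $g$ and $K$ be as above. Then $\mathcal F_\varepsilon$ has a minimizer $u_\varepsilon\in\mathcal U(g)$ with values in $K$. Every sequence $\varepsilon\to0$ has a subsequence for which there are $u\in\mathcal U(g)$ and a relatively closed set $\Sigma\subset D_\infty$ with the following properties. The constants $C$ and $\alpha>0$ depend only on $n$, $X$ and $K$.*

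*(i) **Convergence.** We have $u_\varepsilon\to u$ in $L^2_{loc}$. In $D_\infty\setminus\Sigma$ the convergence is locally uniform, and $|\nabla u_\varepsilon|^2\rightharpoonup|\nabla u|^2$ as measures.*

*(ii) **Energy inequality.** For every $t\ge0$,*
$$E(u(\cdot,t))+2\int_0^t\!\!\int_D|\partial_tu|^2\le E(g).$$

*(iii) **Regularity.** In $D_\infty\setminus\Sigma$, the map $u$ is locally $\alpha$-Hölder continuous for the parabolic distance.*

*(iv) **Singular set.** For every $T>0$,*
$$\mathcal P^n(\Sigma\cap\{t\le T\})\le C\,T\,E(g),\qquad\mathcal H^{n-2}(\Sigma\cap\{t=T\})\le C\,E(g).$$
*If $K$ is contained in a model ball, then $\Sigma=\emptyset$.*

*(v) **The limit problem.** The map $u$ is a weak solution in all of $D_\infty$, and it is stationary in $D_\infty\setminus\Sigma$.*

**Corollary 1.6** (Cones and multiple-valued maps). *If $X$ is an admissible cone, every bounded datum of finite energy generates a global stationary weak solution that is locally Hölder continuous in all of $D_\infty$. This applies to Almgren's space $\mathcal A_Q(\mathbb R^m)$, for all $n$, $m$ and $Q$. In that case, on an open dense set, the solution splits locally into $Q$ solutions of the heat equation.*

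**Remark 1.7** (On the history of the problem). Harmonic maps into singular spaces of nonpositive curvature were developed by Gromov and Schoen [GS92] and by Korevaar and Schoen [KS93]. Mayer [May98] constructed the flow into CAT(0) spaces by semigroup methods. Its regularity was established in 2026 by Lin, Segatti, Sire and Wang [LSSW26], Zhang and Zhu [ZZ26], and Lin and Wang [LW26]. Han, Zhang and Zhu [HZZ26] treat RCD domains.

The closest work to ours is [LSSW26], which uses the same functional $\mathcal F_\varepsilon$. All these results require nonpositive curvature. Abstract convergence theorems for the scheme, such as [GQ26], concern curves of maximal slope rather than pointwise regularity.

When positive curvature is allowed, there is a regularity theory for energy minimizers; see [Alm00, Lin97, BFH+18]. For the flow, Chen and Musina [CM90] treated smooth manifolds with boundary. Zhu [Zhu06] constructed an energy-reducing $Q$-valued flow that is Hölder continuous as a curve in $L^2$. We know of no earlier partial regularity theorem for the flow into general CAT($\kappa$) spaces, polyhedra or $\mathcal A_Q(\mathbb R^m)$.

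**Remark 1.8** (On the scope of the theorem). The bound on $\mathcal P^n(\Sigma)$ has the same dimension as in [CS89]. We treat Euclidean domains and interior regularity only. We do not claim uniqueness in general, nor stationarity across $\Sigma$. General Alexandrov spaces with only a lower curvature bound are not covered.

### 1.4. Comparison inequality and consistency of the scheme

The next result is a metric version of the comparison of Jäger and Kaul [JK79].

**Theorem 1.9** (Comparison inequality). *Let $\mathcal B_R(p)$ be a model ball of CAT($\kappa$) type. Let $u_1,u_2:O\to\mathcal B_{R/4}(p)$ be continuous weak solutions. Then $h=d(u_1,u_2)^2$ satisfies, with an absolute constant $C$,*
$$(\Delta-\partial_t)h\ge-C\kappa\,h\,\big(|\nabla u_1|^2+|\nabla u_2|^2\big).$$

**Corollary 1.10** (Lipschitz regularity and consistency). *Let $u$ and $\Sigma$ be as in Theorem 1.5, and let $z\in D_\infty\setminus\Sigma$.*

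*(a) If $u(z)$ has a neighbourhood of depth $0$, then $u$ is Lipschitz in $(x,t)$ near $z$.*

*(b) If $X$ is a smooth Riemannian manifold near $u(z)$, then $u$ is a smooth solution of the classical flow near $z$.*

*(c) If $X$ is a compact CAT(0) space, then $u$ is the only continuous weak solution in $\mathcal U(g)$, and the whole family $u_\varepsilon$ converges to it.*

### 1.5. About the proof of the main theorem

Following Ilmanen [Ilm94], we regard $u_\varepsilon$ as a solution of the flow in one more space dimension that translates with speed $\varepsilon^{-1/2}$. Struwe's monotonicity formula [Str88] then follows from inner variations alone. A comparison argument in the spirit of Schoen and Uhlenbeck [SU82] shows that $u_\varepsilon$ is Hölder continuous where its energy is small. The exponent is independent of $\varepsilon$, but the estimate is not, because minimality is effective only below the scale $\sqrt\varepsilon$.

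The main step is to make this estimate uniform. In a small CAT($\kappa$) ball one can use convex functions, as in [Caf82]. Near a sharp vertex this fails, since the map could make a thin excursion to the vertex.

We exclude such excursions with the frequency function of Almgren [Alm00], in Poon's parabolic form [Poo96]. For related uses of the frequency, see [CL08, NTTV10, HS24, LSSW26]. A thin excursion has small frequency at one scale, hence at all smaller scales. This contradicts the Hölder exponent of the single minimizer. Thus the map avoids the vertex, and we conclude by induction on the depth and a continuity argument of the type used by Schoen [Sch84].

### 1.6. Plan of the paper

Section 2 collects the properties of the targets and solves the minimization problem. Section 3 derives the energy estimates. Section 4 proves the uniform Hölder estimate. Theorem 1.5 and Corollary 1.6 are proved in Section 5, and the results of Section 1.4 in Section 6.

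## 2. Admissible targets and approximating problems

### 2.1. Three properties of the targets

Throughout, $X$ is admissible. Taking the product with $\mathbb R^j$ preserves cones and CAT($\kappa$) spaces, so it does not increase the depth. Each lemma below is proved by induction on the depth.

**Lemma 2.1.** *If $u\in W^{1,2}_{loc}(\Omega;X)$, then $\xi\mapsto|\partial_\xi u|^2$ is a quadratic form almost everywhere.*

**Proof.** At a density point of a set, the approximate differential depends only on the restriction to that set. For a model ball $\mathcal B_R(q)$, a radial cut-off gives a Lipschitz map $X\to\mathcal B_{R/2}(q)$ that is the identity near $q$. Hence the statement is local in the target.

For CAT($\kappa$) spaces it is the property (ET) of [LW17, §11], applied on two-dimensional slices. In $\mathbb R^j\times\mathcal C$, the squared seminorms of the two components add. That of the second component vanishes almost everywhere where the component equals $o$. Elsewhere it is quadratic by induction. ∎

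**Lemma 2.2** (Lipschitz extensions). *Let $K\subset X$ be compact. There are $\ell,\Lambda>0$ with the following property. If $1\le m\le N$ and $f:\partial B_1^m\to X$ is $L$-Lipschitz, with $L\le\ell$ and image meeting $K$, then $f$ has a $\Lambda L$-Lipschitz extension to $\overline{B_1^m}$.*

**Proof.** By compactness, it suffices to work near one point. In a small CAT($\kappa$) ball, contract $f$ along geodesics to a point of its image. Comparison with the model sphere gives the bound.

In $\mathbb R^j\times\mathcal C$ we extend the components separately, so let $f$ take values in $\mathcal C$. Let $\ell'$ be the constant for the compact set $\{|x|=1\}\subset\mathcal C\setminus\{o\}$. If the image contains a point $x\ne o$ with $L\le\ell'|x|$, dilate by $1/|x|$ and use the induction hypothesis. Otherwise $|f|\le L/\ell'$, and we take the extension $t\xi\mapsto tf(\xi)$. ∎

**Lemma 2.3** (Choice of centres). *Let $p_i$ lie in a compact subset of $X$, and let $0<a_i\to0$. Along a subsequence, there are model balls $\mathcal B_{R_i}(q_i)$ with*
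$$d(p_i,q_i)=O(a_i),\qquad R_i\to0,\qquad R_i/a_i\to\infty.$$

**Proof.** We may assume that $p_i$ converges. In depth $0$, take $q_i=p_i$ and $R_i=\sqrt{a_i}$.

In a chart, write $p_i=(h_i,c_i)\to(0,o)$. If $|c_i|=O(a_i)$ along a subsequence, take $q_i=(h_i,o)$ and $R_i=\sqrt{a_i}$. Otherwise $a_i/|c_i|\to0$. Apply the induction hypothesis in $\mathbb R^j\times(\mathcal C\setminus\{o\})$ to the points $(0,c_i/|c_i|)$ and the numbers $a_i/|c_i|$. Then dilate the resulting balls by $|c_i|$ and translate them by $h_i$. ∎

### 2.2. The minimization problem

**Proposition 2.4.** *The functional $\mathcal F_\varepsilon$ has a $K$-valued minimizer $u_\varepsilon$ in $\mathcal U(g)$, and $\mathcal F_\varepsilon(u_\varepsilon)\le E(g)$.*

**Proof.** The time-independent competitor $g$ gives the bound. In a cone, the radial retraction onto $K$ is 1-Lipschitz and fixes $g$. We may therefore take a $K$-valued minimizing sequence $u_k$.

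Its derivatives are bounded in $L^2(D\times(0,T))$ for every $T$, so a subsequence converges in $L^2_{loc}$. The functions $d(u_k,g)$ vanish at $t=0$ and are bounded in $L^2(0,T;H^1_0)\cap H^1(0,T;L^2)$. Thus the limit belongs to $\mathcal U(g)$. It is a minimizer by lower semicontinuity. ∎

## 3. Energy estimates for the minimizers

### 3.1. The inner variation in time

The following argument is due to Serra and Tilli [ST12]. We use the first-order version found in [PV26].

**Proposition 3.1.** *We have $2\iint|\partial_tu_\varepsilon|^2\le E(g)$ and, for almost every $t$,*
$$E(u_\varepsilon(\cdot,t))+2\int_0^t\!\!\int_D|\partial_tu_\varepsilon|^2\le E(g)+\varepsilon\int_D|\partial_tu_\varepsilon(\cdot,t)|^2.\tag{3.1}$$

**Proof.** Set
$$I(t)=\varepsilon\int_D|\partial_tu_\varepsilon|^2,\qquad L(t)=\int_D|\nabla u_\varepsilon|^2,\qquad \mathcal E(t)=\frac1\varepsilon\int_t^\infty e^{(t-s)/\varepsilon}(I+L)\,ds.$$
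Compare $u_\varepsilon$ with $u_\varepsilon(x,t+\sigma\varphi(t))$, where $\varphi(0)=0$ and $\varphi'\in C_c^\infty(0,\infty)$. Differentiating at $\sigma=0$ and using Fubini's theorem, we get
$$0=\int_0^\infty e^{-t/\varepsilon}\Big((I-L)\varphi'+\frac{I+L}{\varepsilon}\varphi\Big)=\int_0^\infty e^{-t/\varepsilon}(I-L+\mathcal E)\varphi'.$$
Hence $L=\mathcal E+I$, and so $\varepsilon\mathcal E'=\mathcal E-I-L=-2I$. Both claims follow, since $\mathcal E\ge0$ and $\mathcal E(0)\le E(g)$. ∎

### 3.2. Translators and their variations

Let $\lambda\ge0$, and let $\Omega\subset\mathbb R^N$ be open. A Sobolev map $U:\Omega\to X$ is a *$\lambda$-minimizer* if, on each $\Omega'\Subset\Omega$, it minimizes $\int e^{-\lambda y_N}|\nabla U|^2$ under compactly supported perturbations.

**Definition 3.2.** Consider a map $v(y,\tau)=U(y+\lambda\tau e_N)$, defined on a cylinder.

- It is a *minimizing translator* if $U$ is a $\lambda$-minimizer.
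- It is a *regular translator* if $U\in C^{0,\alpha_1}_{loc}$ and, on each $\Omega'$, the map $U$ is minimizing among competitors sufficiently close to it in the uniform distance. The exponent $\alpha_1$ will be fixed in Proposition 4.1.

The word *translator* refers to either case.

Both notions are invariant under parabolic rescaling, which only changes $\lambda$, and under rescaling of the target metric. Whether $v$ is a regular translator depends only on a neighbourhood of its image. The components of a regular translator into a product are regular translators.

Take $\lambda=\varepsilon^{-1/2}$ and $y=(x,y_N)$. Then $U_\varepsilon(y)=u_\varepsilon(x,\sqrt\varepsilon\,y_N)$ is a $\lambda$-minimizer, and its translator is
$$v_\varepsilon(y,\tau)=u_\varepsilon(x,\tau+\sqrt\varepsilon\,y_N).\tag{3.2}$$

**Lemma 3.3** (Variations). *A translator satisfies, at every time $\tau$,*
$$\int\tfrac12|\nabla v|^2\operatorname{div}Y-\pi_v:\nabla Y=\int\pi_v(\partial_\tau,Y),\tag{3.3}$$
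$$\frac{d}{d\tau}\int\tfrac12|\nabla v|^2\phi=\int\tfrac12|\nabla v|^2\partial_\tau\phi-\phi|\partial_\tau v|^2-\pi_v(\partial_\tau,\nabla\phi),\tag{3.4}$$
$$\int\varrho\,\partial_\tau\varrho\,\psi+\varrho\nabla\varrho\cdot\nabla\psi+\gamma|\nabla v|^2\psi\le0.\tag{3.5}$$
*Here $Y$ and $\phi$ are smooth and compactly supported in space. In (3.5), $\varrho=d(q,v)$ and $\psi$ are as in Definition 1.3, and equality holds for balls of conical type.*

**Proof.** Put $w=e^{-\lambda y_N}$. Varying the domain along a vector field $Z$ gives
$$\int w\Big(\tfrac12|\nabla U|^2(\operatorname{div}Z-\lambda Z_N)-\pi_U:\nabla Z\Big)=0.\tag{3.6}$$
On $v$ we have $\partial_\tau=\lambda\partial_N$, so the choice $Z=Y/w$ yields (3.3). Taking $Y=\lambda\phi e_N$ in (3.3) yields (3.4).

For (3.5), let $U_\sigma(y)$ be the point of the radial geodesic from $q$ to $U(y)$ at distance $e^{-\sigma\psi}\varrho$ from $q$. We set $U_\sigma=U$ where $\psi=0$. This is a Sobolev map, and it is uniformly close to $U$ for small $\sigma$.

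In the model plane of curvature $\kappa$, replacing the radius $\varrho\le R$ by $e^{-a}\varrho$, with $a\geq0$, multiplies angular lengths by at most $e^{-\gamma a}$. Indeed, $b\cot b\ge1-b^2/2$ for $0<b\le1$. Triangle comparison therefore gives, for $\sigma\ge0$,
$$|\nabla U_\sigma|^2\le e^{-2\sigma\psi}|\nabla\varrho-\sigma\varrho\nabla\psi|^2+e^{-2\gamma\sigma\psi}\big(|\nabla U|^2-|\nabla\varrho|^2\big).$$
In a cone this is an equality, and it also holds for small $\sigma<0$. Differentiating at $\sigma=0$, we obtain
$$\int w\big(\varrho\nabla\varrho\cdot\nabla\psi+\gamma|\nabla U|^2\psi\big)\le0,$$
with equality in the conical case. It remains to replace $\psi$ by $\psi/w$. ∎

Using (3.4) with the square of a cut-off function, we find that a translator in $Q_1$ satisfies
$$\sup_{|\tau|<9/16}\int_{B_{3/4}}|\nabla v|^2+\iint_{Q_{3/4}}|\partial_\tau v|^2\le C\,\mathsf E,\qquad\mathsf E:=\iint_{Q_1}|\nabla v|^2.\tag{3.7}$$
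Here and in the rest of this section, the constants depend only on $N$. In particular, they do not depend on $\lambda$.

### 3.3. The monotonicity formula

Fix $\chi\in C_c^\infty(B_{3/4};[0,1])$ with $\chi=1$ on $B_{5/8}$. For $z=(y_0,\tau_0)\in Q_{1/2}$ and $s=\tau_0-\tau\in(0,\frac14]$, let
$$G=(4\pi s)^{-N/2}e^{-|y-y_0|^2/4s},\qquad\Phi=\chi^2G,\qquad W=\partial_\tau+\nabla\log\Phi\cdot\nabla.$$
Given $q\in X$, we set $\varrho=d(q,v)$ and define, integrating at time $\tau_0-s$,
$$\Theta(z,s)=s\int|\nabla v|^2\Phi\,dy,\qquad H(z,s)=\int\varrho^2\,\Phi\,dy.$$
Both are smooth in $s$, since the slices of $v$ are translates of one map. A prime denotes $\partial_s$.

**Lemma 3.4** (Monotonicity). *For a translator in $Q_1$,*
$$\Theta'\ge2s\int|\partial_Wv|^2\Phi-Cs\,\mathsf E.\tag{3.8}$$
*Moreover, for $(y,\tau)\in Q_{1/4}$ and $r\le\frac14$,*
$$r^{2-N}\int_{B_r(y)}|\nabla v(\cdot,\tau)|^2\le C\,\Theta\big((y,\tau+r^2),r^2\big)\le C\,\mathsf E.\tag{3.9}$$

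**Proof.** Combining (3.4) for $\phi=\Phi$ with (3.3) for $Y=\nabla\Phi$ gives
$$\frac d{d\tau}\int\tfrac12|\nabla v|^2\Phi=\int\tfrac12|\nabla v|^2(\partial_\tau+\Delta)\Phi-\Phi\,\pi_v:\nabla^2\log\Phi-|\partial_Wv|^2\Phi.$$
The derivatives of $\chi$ are supported at distance at least $\frac18$ from $y_0$. Hence $(\partial_\tau+\Delta)\Phi=O(s)$ and
$$\Phi\nabla^2\log\Phi=-\frac{\Phi}{2s}\,\mathrm{Id}+2G\big(\chi\nabla^2\chi-\nabla\chi\otimes\nabla\chi\big)=-\frac{\Phi}{2s}\,\mathrm{Id}+O(s).$$
Together with (3.7), this proves (3.8). Since $\Theta(z,\frac14)\le C\mathsf E$, we get $\Theta\le C\mathsf E$ for all $s$. Finally, $\Phi\ge cr^{-N}$ on $B_r(y)$ when $y_0=y$ and $s=r^2$. ∎

**Lemma 3.5** (Translators in a model ball). *Let $v$ be a translator in $Q_2$. Suppose that $\varrho=d(q,v)\le1<R$, where $\mathcal B_R(q)$ is a model ball. Then $\mathsf E\le C$, and*
$$\Theta(z,s)\le\frac{C}{|\log s|}\qquad\text{for }z\in Q_{1/2},\ s\le\tfrac1{16}.\tag{3.10}$$
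*Suppose also that $v$ is regular. For small $\theta>0$ and $z=(y,\tau)\in Q_\theta$, put $s_z=\theta+\tau$. Then*
$$|H(z,s_z)-H(0,\theta)|\le C\sqrt\theta,\qquad\varrho(z)^2\le H(0,\theta)+C\sqrt\theta.\tag{3.11}$$

**Proof.** By (3.5), $(\Delta-\partial_\tau)\varrho^2\ge2\gamma|\nabla v|^2$. Testing with a cut-off function gives $\mathsf E\le C$. Testing with $\Phi$ gives
$$H'\ge2\gamma\,\Theta/s+O(s),\quad\text{with equality in the conical case.}\tag{3.12}$$
Since $0\le H\le1$, it follows that $\int_0^{1/4}\Theta\,ds/s\le C$. By (3.8), $\Theta(z,s)\le\Theta(z,\sigma)+Cs$ for $\sigma\in[s,\sqrt s]$. Integrating against $d\sigma/\sigma$ proves (3.10).

The quantities $H(z,s_z)$ and $H(0,\theta)$ are integrals at the same time $-\theta$. The two Gaussians differ by at most $C\sqrt\theta$ in $L^1$, which gives the first part of (3.11). For the second, note that $H(z,0^+)=\varrho(z)^2$ by continuity, and that $H'\ge-Cs$. ∎

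## 4. Regularity of the minimizers

### 4.1. A single minimizer

We write
$$M(U,\Omega)=\sup_{B_r(y)\subset\Omega}r^{2-N}\int_{B_r(y)}|\nabla U|^2.$$

**Proposition 4.1.** *Let $K\subset X$ be compact. There are $\delta_1,\alpha_1\in(0,1)$, depending only on $N$, $X$ and $K$, such that every $\lambda$-minimizer $U:\Omega\to K$ with $M(U,\Omega)\le\delta_1$ belongs to $C^{0,\alpha_1}_{loc}(\Omega)$.*

**Proof.** *Step 1. A reverse Hölder inequality.* We claim that, if $\delta_1$ is small, $B_{2r}\subset\Omega$, $\lambda r\le1$ and $0<\eta<\frac12$, then
$$\int_{B_r}|\nabla U|^2\le C\eta\int_{B_{2r}}|\nabla U|^2+\frac{C}{(\eta r)^N}\Big(\int_{B_{2r}}|\nabla U|\Big)^2.\tag{4.1}$$
Scale so that $r=1$. By averaging, choose $\rho\in(1,2)$ such that the shell $S=B_\rho\setminus B_{\rho-\eta}$ satisfies $\int_S|\nabla U|^2\le C\eta\int_{B_2}|\nabla U|^2$.

Take a Whitney triangulation of $B_\rho$. Its simplices are uniformly nondegenerate, and the diameter of each is comparable to its distance from $\partial B_\rho$ and at most a tenth of that distance. For a vertex $a$, let
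$$r_a=\tfrac12\operatorname{dist}(a,\partial B_\rho),\qquad B^a=B_{r_a}(a),\qquad m_a=\frac1{|B^a|}\int_{B^a}|\nabla U|.$$
The balls $B^a$ have bounded overlap, and $r_am_a\le C\sqrt{\delta_1}$. By the Poincaré inequality, we can choose $V(a)\in K$ with
$$\int_{B^a}d(U,V(a))\le Cr_am_a|B^a|.$$

The balls of adjacent vertices $a$ and $b$ overlap in a set of comparable measure. Hence $d(V(a),V(b))\le Cr_a(m_a+m_b)$. By Lemma 2.2 we can extend $V$ over the successive skeleta. On each simplex, the Lipschitz constant of $V$ is then at most $C\max m_a$, with the maximum taken over its vertices.

It follows that
$$\int_{B_\rho}\frac{d(U,V)}{\operatorname{dist}(\cdot,\partial B_\rho)}\le C\int_{B_\rho}|\nabla U|<\infty,\qquad\int_{B_\rho}|\nabla V|^2\le C\sum_a|B^a|m_a^2.$$
The first bound shows that $V$ and $U$ have the same trace on $\partial B_\rho$.

In the sum, the balls with $r_a\le\eta/3$ lie in $S$, and they contribute at most $C\int_S|\nabla U|^2$. The others contribute at most $C\eta^{-N}(\int_{B_2}|\nabla U|)^2$. The weight $e^{-\lambda y_N}$ varies by a bounded factor on $B_2$, so minimality gives (4.1).

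*Step 2. Decay.* We claim that there are $\theta\in(0,\frac12)$ and $\delta_1>0$ with the following property. If $U:B_1\to K$ is a $\lambda$-minimizer with $\lambda\le\delta_1$ and $M(U,B_1)\le\delta_1$, then $M(U,B_\theta)\le\frac12M(U,B_1)$.

Suppose not. Then there are $\lambda_i$-minimizers $U_i$ with $\lambda_i\to0$ and $a_i^2:=M(U_i,B_1)\to0$, and balls $B_{r_i}(y_i)\subset B_{1/i}$ on which the scaled energy exceeds $a_i^2/2$.

Radial vector fields in (3.6) show that
$$r\mapsto e^{\lambda r}r^{2-N}\int_{B_r(y)}w|\nabla U|^2$$
is nondecreasing. So for each fixed $r\le\frac14$ and all large $i$, we have $\int_{B_r(y_i)}|\nabla U_i|^2\ge\frac14a_i^2r^{N-2}$. Applying (4.1) with a fixed small $\eta$, we obtain
$$\int_{B_{2r}(y_i)}|\nabla U_i|\ge c\,a_i\,r^{N-1},\tag{4.2}$$
with $c>0$ independent of $r$.

The Poincaré inequality and Lemma 2.3 give model balls $\mathcal B_{R_i}(q_i)$ with $R_i/a_i\to\infty$, such that $\varrho_i=d(q_i,U_i)$ satisfies $\int_{B_1}\varrho_i^2=O(a_i^2)$. The number of dyadic radii between $\sqrt{a_iR_i}$ and $R_i$ tends to infinity, while the total energy is at most $a_i^2$. We can therefore decrease $R_i$, keeping $R_i/a_i\to\infty$, so that
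$$\int_{A_i}|\nabla U_i|^2=o(a_i^2),\qquad A_i=\{R_i/2\le\varrho_i<R_i\}.$$

The measure of $\{\varrho_i\ge R_i/2\}$ tends to zero, so this set contributes $o(a_i)$ to (4.2). By the Cauchy–Schwarz inequality,
$$\liminf_{i\to\infty}\,a_i^{-2}\int_{B_{3r}\cap\{\varrho_i<R_i/2\}}|\nabla U_i|^2\ge c\,r^{N-2}.\tag{4.3}$$

Choose $\zeta_i\in C_c^\infty([0,R_i);[0,1])$ equal to $1$ on $[0,R_i/2]$, with $|\zeta_i'|\le4/R_i$. Put $F_i=\int_0^{\varrho_i}t\,\zeta_i(t)\,dt$. Then $0\le F_i\le\varrho_i^2$, and (3.5) gives
$$\Delta F_i-\lambda_i\partial_NF_i\ge\tfrac12\zeta_i(\varrho_i)|\nabla U_i|^2-4|\nabla U_i|^2\mathbf 1_{A_i}.$$
A subsequence of $a_i^{-2}F_i$ therefore converges in distributions to a nonnegative subharmonic function $F$. By (4.3), $\Delta F(B_r)\ge cr^{N-2}$ for all small $r$.

The derivative of the mean of $F$ over $\partial B_r$ is then at least $c/r$. Thus this mean tends to $-\infty$ as $r\to0$, which contradicts $F\ge0$.

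*Step 3. Conclusion.* Start from any ball in $\Omega$ of radius $r_0$ with $\lambda r_0\le\delta_1$, and iterate Step 2. Morrey's lemma gives the result, with $\theta^{2\alpha_1}=\frac12$. ∎

From now on, $\alpha_1$ is the exponent associated with the space $X$ and the set $K$ of Theorem 1.5. It stays fixed when we consider other admissible spaces in the induction below.

### 4.2. Estimates independent of the regularization

We call $S\subset X$ a *Hölder set*, with constants $C_0$ and $\alpha>0$, if every regular translator $v$ in $Q_1$ with values in $S$ satisfies
$$d(v(z),v(z'))\le C_0|z-z'|^\alpha\operatorname{osc}_{Q_1}v\qquad\text{for }z,z'\in Q_{1/2}.$$
The constants must be independent of $\lambda$. By scaling and iteration, $S$ is a Hölder set as soon as there is $\theta\in(0,1)$ such that
$$\operatorname{osc}_{Q_\theta}v\le\tfrac12\operatorname{osc}_{Q_2}v\tag{4.4}$$
for all regular translators $v:Q_2\to S$.

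**Lemma 4.2** (Propagation of small oscillation). *Given $C_0$ and $\alpha$, there is $\delta>0$ with the following property. Let $v$ be a regular translator in $Q_1$, and let $\omega:Q_1\to(0,\infty)$ satisfy $|\omega(z)-\omega(z')|\le d(v(z),v(z'))$. Call $Q_r(z)\subset Q_1$ good if $\operatorname{osc}_{Q_r(z)}v\le\omega(z)$. Assume that:*

*(a) for each $z$, the closed ball of radius $\omega(z)$ about $v(z)$ is a Hölder set with constants $C_0$ and $\alpha$;*

*(b) every good cylinder satisfies $r^{-N}\iint_{Q_r(z)}|\nabla v|^2\le\delta\,\omega(z)^2$.*

*Then $Q_{1/8}$ is good.*

**Proof.** Fix $\eta>0$ with $(1+\eta)^{65}\le\frac32$, and let $Q_r(z)$ be good. By (b), (3.7) and the Poincaré inequality, the mean of $d(v(z'),v(z''))^2$ over $z',z''\in Q_{r/2}(z)$ is at most $C\delta\,\omega(z)^2$. Combining this with the Hölder bound from (a), we get, for small $\delta$,
$$\operatorname{osc}_{Q_{r/2}(z)}v\le\eta\,\omega(z).\tag{4.5}$$

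Let $A(\sigma)$ be the statement that, for each $z\in Q_{1/2}$, the cylinder with centre $z$ and radius $\sigma(\frac12-|z|)$ is good. By continuity, $A(\sigma)$ holds for all small $\sigma$. We show that $A(\sigma)$ implies $A(2\sigma)$ when $\sigma\le\frac18$.

Let $r=\sigma(\frac12-|z|)$. Every $z'\in Q_{2r}(z)$ satisfies $\frac12-|z'|\ge\frac34(\frac12-|z|)$. So (4.5) gives $\operatorname{osc}_{Q_{r/4}(z')}v\le\eta\,\omega(z')$.

Divide the segment from $z$ to any point of $Q_{2r}(z)$ into $65$ equal steps. Each step has parabolic length less than $r/4$, and along it $\omega$ grows by a factor of at most $1+\eta$. Hence
$$\operatorname{osc}_{Q_{2r}(z)}v\le2\big((1+\eta)^{65}-1\big)\omega(z)\le\omega(z).$$
Therefore $A(\frac14)$ holds, and we take $z=0$. ∎

**Proposition 4.3.** *Every point of an admissible space has a neighbourhood that is a Hölder set.*

By compactness, all closed balls of a fixed small radius centred in a given compact set are then Hölder sets, with common constants.

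**Proof.** We argue by induction on the depth.

*Step 1. Depth zero.* Let $\mathcal B_R(p)$ be a model ball of CAT($\kappa$) type, and let $v:Q_2\to\mathcal B_{R/4}(p)$ be a nonconstant regular translator. For each $q$ in the image, $\mathcal B_{3R/4}(q)$ is a model ball whose radius exceeds $\operatorname{osc}_{Q_2}v$. Rescale the metric so that this oscillation is $1$. Then Lemma 3.5 applies with any such $q$.

Fix $L$ so that the Gaussian with $s=\theta$ has mass at most $\frac1{32}$ outside $B_{L\sqrt\theta}$. Apply the Poincaré inequality on this ball at time $-\theta$. It gives a point $q$ in the image for which
$$H(0,\theta)\le\tfrac1{32}+C_L\,\Theta(0,\theta).$$
For small $\theta$, (3.10) and (3.11) give $d(q,v)^2\le\frac1{16}$ on $Q_\theta$. This proves (4.4). The same argument shows that $\mathbb R^j$ is a Hölder set.

*Step 2. Reductions in the inductive step.* Treating the two components of $\mathbb R^j\times\mathcal C$ separately, it suffices to show that $\mathcal C$ is a Hölder set. We may assume the proposition for $\mathcal C\setminus\{o\}$. By compactness of $\{|x|=1\}$ and dilation, there is $\rho_0\in(0,\frac14)$ such that the closed balls of radius $\rho_0|x|$ about the points $x\ne o$ are Hölder sets with common constants.

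Let $v:Q_2\to\mathcal C$ be a bounded regular translator, dilated so that $\sup|v|=1$. If $\operatorname{osc}_{Q_2}v\le\rho_0/2$, the image lies in one of these balls, and (4.4) follows. It therefore suffices to find a cylinder about $0$, independent of $v$, on which $\operatorname{osc}v\le\rho_0/4$.

Put $\eta=\rho_0/8$. We shall choose first a small $\beta<\min\{\frac1{16},\frac{\alpha_1}4\}$, and then $\theta$ small in terms of $\beta$ and $\eta$. If $|v|\le\eta$ on $Q_\theta$, we are done. Otherwise, apply Lemma 3.5 with $q=o$. In terms of the frequency $\mathcal N=\Theta/H$, it gives
$$H(z,s_z)\ge\eta^2/2,\qquad\mathcal N(z,s_z)\le\beta\qquad\text{for all }z\in Q_\theta.\tag{4.6}$$

*Step 3. The frequency stays small.* We claim that, for $z\in Q_\theta$ and $0<s\le s_z$,
$$\mathcal N(z,s)<2\beta,\qquad H(z,s)\ge\tfrac14\eta^2s^{4\beta}>\sqrt s.\tag{4.7}$$
The equality in (3.5), with $\psi=\Phi$, reads
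$$\Theta/s=-\int\varrho\,(W\varrho)\,\Phi.$$
Since $|W\varrho|\le|\partial_Wv|$, the Cauchy–Schwarz inequality and (3.8) give $\Theta'\ge2\Theta^2/(sH)-Cs$. Together with the equality in (3.12), this yields
$$\mathcal N'\ge-\frac{Cs(1+\mathcal N)}{H},\qquad(\log H)'\le\frac{2\mathcal N}s+\frac{Cs}H.$$

Consider an interval $[s,s_z]$ on which $\mathcal N\le2\beta$ and $H(z,\sigma)\ge\sqrt\sigma$. Integrating these inequalities and using (4.6), we find
$$\mathcal N(z,s)\le\beta+C\theta^{3/2},\qquad H(z,s)\ge e^{-C\theta^{3/2}}\,\frac{\eta^2}2\Big(\frac s{s_z}\Big)^{4\beta}.$$
For small $\theta$, these bounds imply (4.7) at $s$, which is strictly stronger than what we assumed. The claim follows by continuity in $s$.

*Step 4. The map avoids the vertex.* Suppose that $v(z)=o$ for some $z\in Q_\theta$. Since $v$ is bounded and locally of class $C^{0,\alpha_1}$, we have $H(z,s)=O(s^{\alpha_1})$ as $s\to0$, with a constant that may depend on $v$. This contradicts (4.7), because $4\beta<\alpha_1$.

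*Step 5. Conclusion.* We apply Lemma 4.2, rescaled to $Q_{\theta/2}$, with $\omega=\rho_0|v|>0$. Hypothesis (a) holds by Step 2. To check (b), let $Q_r(z)\subset Q_{\theta/2}$ be good, with $z=(y,\tau)$.

Put $z^*=(y,\tau+2r^2)\in Q_\theta$, and let $s\in(r^2,3r^2)$. The times $\tau+2r^2-s$ are exactly the times of $Q_r(z)$, and $s\le s_{z^*}$. Consider $f=\chi|v|$ at such a time, and let $\bar f$ and $\operatorname{Var}f$ be its mean and variance for the measure $G\,dy$ associated with $(z^*,s)$. Then $H=\bar f^2+\operatorname{Var}f$. The Gaussian Poincaré inequality and (4.7) give
$$\operatorname{Var}f\le2s\int|\nabla f|^2G\le4\Theta+Cs\le(8\beta+C\sqrt s)H.$$

The ball $B_r(y)$ has Gaussian measure at least $c(N)>0$, and $f\le2|v(z)|$ on it. Hence
$$H\le8|v(z)|^2+C\operatorname{Var}f.$$
For small $\beta$ and $\theta$, we deduce that $H(z^*,s)\le16|v(z)|^2$. Consequently,
$$r^{-N}\iint_{Q_r(z)}|\nabla v|^2\le C\sup_{r^2<s<3r^2}\Theta(z^*,s)\le C\beta\rho_0^{-2}\,\omega(z)^2.$$
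This is (b), provided $\beta$ is small.

Thus $Q_{\theta/16}$ is good, and its image lies in one of the Hölder sets of Step 2. On a smaller cylinder, whose radius is independent of $v$, the oscillation is at most $\rho_0/4$. ∎

**Theorem 4.4** (Uniform small-energy regularity). *There are $\delta_0,\alpha,C>0$, depending only on $N$, $X$ and $K$, with the following property. If $v:Q_1\to K$ is a minimizing translator and $\iint_{Q_1}|\nabla v|^2\le\delta_0$, then $v$ is regular in $Q_{1/4}$, and*
$$d(v(z),v(z'))\le C|z-z'|^\alpha\qquad\text{for }z,z'\in Q_{1/64}.$$

**Proof.** By (3.9), $M(v(\cdot,\tau),B_{1/4})\le C\delta_0$ for all $|\tau|<\frac1{16}$. Proposition 4.1 shows that $v$ is regular in $Q_{1/4}$.

By Proposition 4.3, the closed balls of some fixed radius $\omega$ centred in $K$ are Hölder sets with common constants. Apply Lemma 4.2 in $Q_{1/4}$ with this constant $\omega$. Hypothesis (b) follows from (3.9) when $\delta_0$ is small. Hence $v(Q_{1/32})$ lies in one of these Hölder sets. ∎

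## 5. Convergence to the heat flow

### 5.1. Convergence of the energy

We set
$$\mu_\varepsilon=\big(|\nabla u_\varepsilon|^2+\varepsilon|\partial_tu_\varepsilon|^2\big)\,dx\,dt.$$

**Lemma 5.1.** *Let $X$ be admissible, and let $u_\varepsilon:O\to X$ be maps whose lifts (3.2) are locally regular translators. Suppose that their derivatives are bounded in $L^2_{loc}$, that $u_\varepsilon\to u$ locally uniformly, and that $\mu_\varepsilon\rightharpoonup\mu$ as $\varepsilon\to0$. Then $\mu=|\nabla u|^2\,dx\,dt$.*

**Proof.** Lower semicontinuity gives $\mu\ge|\nabla u|^2$. Where $u_\varepsilon$ takes values in a model ball $\mathcal B_R(q)$, inequality (3.5) reads
$$(\Delta+\varepsilon\partial_{tt}-\partial_t)\,d(q,u_\varepsilon)^2\ge2\gamma\mu_\varepsilon.$$
By uniform convergence,
$$(\Delta-\partial_t)\,d(q,u)^2\ge2\gamma\mu\qquad\text{in }u^{-1}(\mathcal B_R(q)),\tag{5.1}$$
with equality in the conical case. The assertion is local, and we argue by induction on the depth.

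*Depth zero.* Locally, the balls $\mathcal B_R(u(z))$ are model balls of CAT($\kappa$) type, with one $\kappa$ and for all small $R$. Take $0\le\varphi\in C_c^\infty(\mathbb R^{n+1})$ with integral $1$. For each $z$, test (5.1), with $q=u(z)$, against $\varphi_r=r^{-n-1}\varphi((\cdot-z)/r)$. For small $r$ we get
$$2\gamma\int\varphi_r\,d\mu\le\int\frac{d(u(z+r\xi),u(z))^2}{r^2}\,(\Delta\varphi+r\partial_t\varphi)(\xi)\,d\xi.$$
Regard both sides as functions of $z$, and let $r\to0$. The left-hand side converges weakly to $2\gamma\mu$. The right-hand side converges in $L^1_{loc}$ to
$$\int\pi_u(\xi,\xi)\,\Delta\varphi(\xi)\,d\xi=2|\nabla u|^2.$$
Letting $R\to0$, so that $\gamma\to1$, gives $\mu\le|\nabla u|^2$.

*Inductive step.* The energies of the two components of $\mathbb R^j\times\mathcal C$ add, so we may assume that $X=\mathcal C$. Let $\varrho=|u|$. By induction, $\mu=|\nabla u|^2$ on the open set $\{\varrho>0\}$.

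Test the equality (5.1), with $q=o$, against $\phi\,(1-\varrho/\delta)_+$, where $0\le\phi\in C_c^\infty(O)$. This is allowed because the function is continuous and lies in $H^1$. We obtain
$$\int_{\{\varrho=0\}}\phi\,d\mu\le\iint_{\{0<\varrho<\delta\}}\phi|\nabla\varrho|^2+O(\delta).$$
Letting $\delta\to0$ gives $\mu(\{\varrho=0\})=0$. ∎

### 5.2. The convergence argument

**Proof of Theorem 1.5.**

*Step 1. Compactness and the energy inequality.* By Proposition 3.1, along a subsequence $u_\varepsilon\to u$ in $L^2_{loc}$ and $\mu_\varepsilon\rightharpoonup\mu$. Moreover,
$$\mu(D\times J)\le E(g)\,|J|\qquad\text{for every interval }J\subset(0,\infty).\tag{5.2}$$
As in Proposition 2.4, $u\in\mathcal U(g)$.

The last term of (3.1) tends to zero in $L^1(0,\infty)$. Integrating (3.1) over time intervals and using lower semicontinuity gives (ii) for almost every $t$. The map $t\mapsto u(\cdot,t)$ is continuous for the $L^2$ distance, so lower semicontinuity of $E$ gives (ii) for every $t$.

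*Step 2. The singular set.* Put $\delta_2=2^{-n-1}\delta_0$, and define
$$\Sigma=\Big\{z\in D_\infty:\ \mu\big(\overline{P_r(z)}\big)\ge\delta_2r^n\ \text{ whenever }\overline{P_r(z)}\subset D_\infty\Big\}.$$
This set is relatively closed.

Let $S\subset\Sigma\cap\{t\le T\}$ be compact. For small $r$, take a maximal family of disjoint closed cylinders of radius $r$ centred in $S$. By (5.2), it has at most $CTE(g)r^{-n}$ members. If $S\subset\{t=T\}$, it has at most $CE(g)r^{2-n}$ members. The concentric cylinders of radius $3r$ cover $S$. This proves the two bounds in (iv).

*Step 3. Regularity outside $\Sigma$.* For $z=(x,t)$, let $\hat z=((x,0),t)$. If $\overline{P_{2r}(z)}\subset D_\infty$ and $\sqrt\varepsilon\le r$, then (3.2) and Fubini's theorem give
$$r^{-n}\mu_\varepsilon(P_{r/2}(z))\le r^{-N}\iint_{Q_r(\hat z)}|\nabla v_\varepsilon|^2\le2r^{-n}\mu_\varepsilon(P_{2r}(z)).\tag{5.3}$$
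If $z\notin\Sigma$, there is $r$ such that the right-hand side is less than $\delta_0$ for all small $\varepsilon$. By Theorem 4.4, the maps $u_\varepsilon(x,t)=v_\varepsilon((x,0),t)$ are then uniformly Hölder continuous in $P_{r/64}(z)$. This gives (iii) and the locally uniform convergence. Lemma 5.1 completes the proof of (i).

*Step 4. Absence of singularities in a model ball.* Suppose that $K$ lies in a model ball. Let $z\in D_\infty$, and fix $r_0$ with $\overline{P_{4r_0}(z)}\subset D_\infty$. After rescaling the domain and the metric, Lemma 3.5 applies to $v_\varepsilon$ in $Q_{2r_0}(\hat z)$. By (3.9), (3.10) and (5.3), for small $r$,
$$r^{-n}\mu(P_{r/2}(z))\le\frac{C}{|\log(r/r_0)|}.$$
Hence $z\notin\Sigma$, which completes (iv).

*Step 5. Stationarity.* Writing (3.3) in the variables $(x,t)$, for horizontal and for vertical vector fields, gives
$$\iint\tfrac12\big(|\nabla u_\varepsilon|^2+\varepsilon|\partial_tu_\varepsilon|^2\big)\operatorname{div}Y-\pi_{u_\varepsilon}:\nabla Y=\iint\pi_{u_\varepsilon}(\partial_t,Y+\varepsilon\partial_tY),$$
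$$\iint\phi|\partial_tu_\varepsilon|^2=\iint\tfrac12\big(|\nabla u_\varepsilon|^2-\varepsilon|\partial_tu_\varepsilon|^2\big)\partial_t\phi-\pi_{u_\varepsilon}(\partial_t,\nabla\phi).$$
The terms with a factor $\varepsilon$ tend to zero by Proposition 3.1.

Along a subsequence, $\pi_{u_\varepsilon}\rightharpoonup\pi_u+\nu$ as matrix-valued measures. By lower semicontinuity in each direction, $\nu$ is positive semidefinite. Outside $\Sigma$, its spatial diagonal entries vanish by (i). Hence all its entries vanish there, except possibly $\nu_{tt}\ge0$. Passing to the limit gives (1.2) and (1.3) in $D_\infty\setminus\Sigma$.

*Step 6. The equation across $\Sigma$.* By (5.1) and Lemma 5.1, condition (1.1) holds when $\phi$ is supported outside $\Sigma$. For a fixed model ball and a fixed $\zeta$, its left-hand side has the form
$$\iint a\cdot\nabla\phi+b\,\phi,\qquad a\in L^2_{loc}(D_\infty),\quad b\in L^1_{loc}(D_\infty).$$

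Now let $0\le\phi\in C_c^\infty(D_\infty)$. By Step 2, $\Sigma\cap\operatorname{supp}\phi$ is covered by $O(r^{-n})$ cylinders of radius $3r$ with bounded overlap. So there are smooth functions $0\le\eta_r\le1$, equal to $1$ near this set, with $|\nabla\eta_r|\le C/r$ and $|\operatorname{supp}\eta_r|=O(r^2)$.

In particular, $\nabla\eta_r$ is bounded in $L^2$, while the measure of its support tends to zero. Testing with $\phi(1-\eta_r)$ and letting $r\to0$ gives (1.1) for $\phi$, including the case of equality. This proves (v). ∎

**Proof of Corollary 1.6.** In a cone, $K$ lies in a model ball, so $\Sigma=\emptyset$. The space $\mathcal A_Q(\mathbb R^m)$ is an admissible cone by Appendix A.

The number of distinct points of $u(z)$ is lower semicontinuous and at most $Q$. It is therefore locally constant on an open dense set. Near a point of this set, $u$ takes values in the subset $\mathbb R^j\times\{o\}$ of a chart, where the distinct points are linear functions of the $\mathbb R^j$ variable. They solve the heat equation by Remark 1.4. ∎

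## 6. The comparison inequality

**Proof of Theorem 1.9.**

*Step 1. A four-point inequality.* Let $q_1,a_1,a_2,q_2\in\mathcal B_{R/4}(p)$, and suppose that $d(q_1,q_2)+d(a_1,q_1)+d(a_2,q_2)\le\ell\le R$. We claim that
$$d(a_1,q_2)^2+d(a_2,q_1)^2\le d(a_1,a_2)^2+d(q_1,q_2)^2+(1+C\kappa\ell^2)\sum_{i=1}^2d(a_i,q_i)^2.\tag{6.1}$$
By the four-point condition [BH99, II.1.11], the model plane contains a quadrilateral with the same side lengths and with diagonals at least as long. So it suffices to prove (6.1) in the model plane.

There, the mixed derivative $\nabla_x\nabla_y\,d(x,y)^2$ has norm at most $2(1+C\kappa\,d(x,y)^2)$. Integrate it over the product of the geodesics $[q_1,a_1]$ and $[q_2,a_2]$, and use $2ab\le a^2+b^2$. This gives (6.1).

*Step 2. Mean values.* Let $G(x,t)=(-4\pi t)^{-n/2}e^{|x|^2/4t}$ for $t<0$. On the set $\{G>1\}$, put
$$\Gamma=G-1-\log G,\qquad k=\frac{|x|^2}{4t^2},$$
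and extend both functions by zero. They are nonnegative and integrable, with compact support. Watson's mean value formula [Wat73] states that $(\Delta+\partial_t)\Gamma-k$ is minus the Dirac mass at the origin.

In particular $\int k=1$. Moreover, with $c=\int\Gamma$, we have $\int k\,\pi(x,x)=2c\operatorname{tr}\pi$ for every symmetric bilinear form $\pi$ on $\mathbb R^n$. Write
$$k_r[f](z)=\int k(x,t)\,f\big(z+(rx,r^2t)\big)\,dx\,dt,$$
and define $\Gamma_r[f]$ in the same way. Suppose that $f$ is continuous and $(\Delta-\partial_t)f\ge m$, with $0\le m\in L^1_{loc}$. Then mollification and Fatou's lemma give
$$k_r[f]-f\ge r^2\,\Gamma_r[m].\tag{6.2}$$

*Step 3. Conclusion.* Let $z$ range over a compact subset of $O$. Put $q_i=u_i(z)$ and $\ell=h(z)^{1/2}+2\omega(r)$. Here $\omega(r)>0$ bounds the oscillation of $u_1$ and $u_2$ on the sets of integration, and $\omega(r)\to0$ as $r\to0$.

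For small $r$, the balls $\mathcal B_\ell(q_i)$ are model balls. Apply (1.4) and (6.2) to $d(u_1,q_2)^2$ and to $d(u_2,q_1)^2$. Combining the results with (6.1), we obtain, at the point $z$,
$$\frac{k_r[h]-h}{r^2}\ge\sum_{i=1}^2\left((2-\kappa\ell^2)\,\Gamma_r\big[|\nabla u_i|^2\big]-(1+C\kappa\ell^2)\frac{k_r\big[d(u_i,q_i)^2\big]}{r^2}\right).$$

Let $r\to0$. The left-hand side converges to $c(\Delta-\partial_t)h$ in distributions, and $\ell^2\to h$ locally uniformly. In $L^1_{loc}$ we have
$$\Gamma_r\big[|\nabla u_i|^2\big]\to c|\nabla u_i|^2,\qquad r^{-2}k_r\big[d(u_i,q_i)^2\big]\to2c|\nabla u_i|^2.$$
For the last limit, note that the shift in time changes $u_i$ by only $O(r^2)$ in $L^2_{loc}$. The leading terms cancel, and the theorem follows. ∎

**Proof of Corollary 1.10.** (a) Choose a small cylinder $P=P_{r_0}(z)$, and let $\xi\in\mathbb R^{n+1}$ be small. By Theorem 1.9, the function $h=d(u(\cdot+\xi),u)^2$ satisfies
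$$(\Delta-\partial_t)h\ge-Vh\quad\text{in }P,\qquad V=C\kappa\big(|\nabla u|^2+|\nabla u|^2(\cdot+\xi)\big).$$
Inequality (1.4) with $q=u(z')$, together with the Hölder continuity of $u$, gives $\iint_{P_r(z')}|\nabla u|^2\le Cr^{n+2\alpha}$ for $z'$ near $z$. The same bound therefore holds for $V$.

Test the inequality for $h$ with a cut-off heat kernel centred at $z'$, and sum over dyadic cylinders. For $P_r(z')\subset P$ we get
$$h(z')\le\frac C{r^{n+2}}\iint_Ph+Cr^{2\alpha}\sup_{P_r(z')}h.$$
Let $\sigma(z')$ be the parabolic distance from $z'$ to $\partial P$, and let $S=\sup_P\sigma^{n+2}h$. Taking $r=\sigma(z')/2$ gives
$$S\le C\iint_Ph+Cr_0^{2\alpha}S.$$
For small $r_0$, it follows that $S\le C\iint_Ph\le C\|\xi\|^2$, where $\|\xi\|$ is the Euclidean norm. This is the Lipschitz bound.

(b) In coordinates on the target, the Euler–Lagrange equation of $\mathcal F_\varepsilon$ near $z$ is
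$$\partial_tu_\varepsilon^k-\varepsilon\partial_{tt}u_\varepsilon^k-\Delta u_\varepsilon^k=\Gamma^k_{ij}(u_\varepsilon)\big(\nabla u_\varepsilon^i\cdot\nabla u_\varepsilon^j+\varepsilon\,\partial_tu_\varepsilon^i\,\partial_tu_\varepsilon^j\big),$$
where $\Gamma^k_{ij}$ are the Christoffel symbols. By Theorem 1.5(i), the spatial gradients converge strongly in $L^2$ near $z$. Hence $u$ solves the classical equation in distributions. It is Lipschitz by (a), and so it is smooth by linear parabolic theory.

(c) The whole of $X$ is a model ball with $\kappa=0$ and arbitrarily large radius. Thus $\Sigma=\emptyset$, and $u$ is continuous. Let $\tilde u\in\mathcal U(g)$ be another continuous weak solution. By Theorem 1.9, $h=d(u,\tilde u)^2$ is a subsolution of the heat equation. It belongs to $L^2(0,T;H^1_0)\cap H^1(0,T;L^2)$ and vanishes at $t=0$. Testing with $h$ gives $h=0$. In particular, all subsequential limits of $u_\varepsilon$ coincide. ∎

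## Appendix A. Examples of admissible targets

*Upper curvature bounds.* Compact locally CAT($\kappa$) spaces have depth $0$, whatever their dimension. Closed Riemannian manifolds and finite spherical buildings are examples.

*Cones.* The cone over a closed Riemannian manifold is a smooth manifold away from the vertex, so it has depth at most $1$. This includes cones of arbitrarily small opening.

*Polyhedra.* Let $X$ be a connected finite Euclidean simplicial complex of dimension $m$, with its length metric. Near a point in the interior of a $j$-dimensional face, $X$ is isometric to $\mathbb R^j\times\mathcal C$, where $\mathcal C$ is a polyhedral cone of dimension at most $m-j$ [BH99, Chapter I.7]. Every point of $\mathcal C\setminus\{o\}$ lies in the interior of a face of positive dimension. Induction on $m-j$ shows that $X$ has depth at most $m-j$ near the given point.

*Flat orbifolds.* Let $\Gamma$ be a finite orthogonal group acting on $\mathbb R^l$. Near the class of a point $x$, the cone $\mathbb R^l/\Gamma$ is isometric to $F\times(F^\perp/\Gamma_x)$, where $F$ is the fixed space of the stabilizer $\Gamma_x$. Nonzero vectors of $F^\perp$ have strictly smaller stabilizers in $\Gamma_x$. Admissibility follows by induction on the order of the stabilizer. In particular, $\mathcal A_Q(\mathbb R^m)=(\mathbb R^m)^Q/S_Q$ is an admissible cone.
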